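\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}\newcommand{\F}{\mathbb F}\newcommand{\D}{\mathbb D}
\newcommand{\OO}{\mathcal O}\newcommand{\LL}{\mathcal L}\newcommand{\Nm}{\mathcal N}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}\newcommand{\fp}{\mathfrak p}\newcommand{\fr}{\mathfrak r}
\newcommand{\fe}{\mathfrak e}\newcommand{\fB}{\mathfrak B}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SO}{SO}
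\DeclareMathOperator{\Spin}{Spin}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\mob}{mob}

\title[The converse theorem for Borcherds products]{The converse theorem for Borcherds products in all dimensions $n\ge2$ and over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the converse theorem for Borcherds products, up to a power, for every even lattice of signature $(n,2)$ with $n\ge 2$. This includes Hilbert modular surfaces and compact Shimura surfaces of any level. On products of modular curves, where the Koecher principle fails, the theorem holds for divisors. No power is needed if the lattice splits a hyperbolic plane locally. In general a power is needed, and its exponent is unbounded. The proof determines the kernel of the Kudla--Millson lift, and all cohomological relations among special divisors, over every totally real field.
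\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The multiplicative lift of Borcherds \cite{Bor98} turns elliptic modular forms with a pole at the cusp into orthogonal modular forms with product expansions and known divisors. Let $(L,q)$ be an even lattice of signature $(n,2)$ with hermitian domain $\D$ and discriminant kernel $\Gamma(L)$. Let $f\in M^!_{L^-,1-n/2}$ be a weakly holomorphic form for the dual Weil representation, with Fourier coefficients $c(\mu,m)$ and integral principal part. Its lift $\Psi(f)$ is a meromorphic modular form for $\Gamma(L)$ of weight $c(0,0)/2$, and
\[
\dv\Psi(f)=\frac12\sum_{\mu\in L'/L}\sum_{m>0}c(\mu,-m)Z(\mu,m),\qquad Z(\mu,m)=\sum_{x\in\mu+L,\ q(x)=m}\D_x,
\]
where $\D_x=\{z\in\D\mid z\perp x\}$. Throughout, orthogonal modular forms have rational weight and a unitary multiplier system.

Borcherds asked whether every form with such a divisor arises in this way \cite[Problem 16.10]{Bor98}. For $n=1$ the answer is no \cite[\S8.3]{BO10}. We settle the question for all other $n$.

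\begin{thm}\label{thm:main}
For every even lattice $L$ of signature $(n,2)$ with $n\ge2$ there is an integer $N\ge1$ with the following properties. Let $F$ be a meromorphic modular form for a finite index subgroup of $\Gamma(L)$ whose divisor is a linear combination of the $Z(\mu,m)$.
\begin{enumerate}
\item[a)] There is an $f\in M^!_{L^-,1-n/2}$ with integral principal part such that $\dv\Psi(f)=N\dv F$.
\item[b)] Unless $n=2$ and $L$ has Witt rank $2$, the form $F^N$ is a constant multiple of $\Psi(f)$.
\item[c)] If $L\otimes\Z_p$ splits a hyperbolic plane for every prime $p$, one may take $N=1$.
\end{enumerate}
\end{thm}

The closest earlier result is due to Metzler \cite{Met25}. It assumes that $L$ splits a hyperbolic plane over $\Z$ and that $n>3$, or that $n=3$ and the Witt rank is $1$. The case $n=2$ is left open there. Before that, Bruinier treated lattices splitting two hyperbolic planes, one of which may be scaled, and, after passing to a sublattice, lattices of prime level and Witt rank $2$ with $n\ge3$ \cite{Bru02,Bru14}. Unimodular lattices and anisotropic discriminant forms are studied by the doubling method in \cite{BF10,Ste23}. For $n=2$ the theorem was known for particular lattices, such as those attached to Hilbert modular groups of prime discriminant \cite{Bru08}.

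The exception in b) is forced. In that case the modular variety is affine, and $F$ may be multiplied by the exponential of any regular function. (Borcherds products without zeros in that setting are studied in \cite{BK24}.) The exponent $N$ cannot be removed either, nor bounded independently of $L$.

\begin{thm}\label{thm:sharp}
\begin{enumerate}
\item[a)] For $L=II_{26,2}(2)$, every $N$ as in Theorem~\ref{thm:main} is divisible by $3$.
\item[b)] For each prime $\ell\ge5$ there is an anisotropic even lattice of signature $(2,2)$ for which every such $N$ is divisible by $\ell$.
\end{enumerate}
\end{thm}

Theorem~\ref{thm:main} also implies a version for arbitrary congruence subgroups and arbitrary components of special divisors (Corollary~\ref{cor:cong}).

\subsection*{The Kudla--Millson lift}

By work of Bruinier and Funke \cite{Bru02,BF04,Bru14}, the converse theorem is governed by the Kudla--Millson lift $\Lambda$. It maps the space $S_{L,k}$ of cusp forms of weight $k=1+n/2$ to closed $(1,1)$-forms on the modular variety. We study it for even lattices over any totally real field $\F$ which have signature $(n,2)$ at one real place and are positive definite at the others.

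The Fourier coefficients $a_g(i)$ of $g\in S_{L,k}$ at all cusps and the special divisors $Z(i)$ are indexed by the same set $I$. For $\F=\Q$ this is the set of pairs $(\mu,m)$. For a finitely supported function $c$ on $I$ put $Z(c)=\sum c(i)Z(i)$ and $c(g)=\sum c(i)a_g(i)$. Following \cite{Bru14}, let
\[
S^+_{L,k}=\{g\in S_{L,k}\mid c(g)=0\text{ whenever }Z(c)\text{ is the zero divisor}\}.
\]

\begin{thm}\label{thm:KM}
Let $n\ge2$, let $\F$ be totally real, and let $L$ be any even lattice as above.
\begin{enumerate}
\item[a)] The kernel of $\Lambda$ is the orthogonal complement of $S^+_{L,k}$. It is zero if $L$ splits a hyperbolic plane at every finite place.
\item[b)] A divisor $Z(c)$ is cohomologous to a multiple of the K\"ahler class if and only if $Z(c)=Z(c')$ for some $c'$ which annihilates $S_{L,k}$.
\end{enumerate}
\end{thm}

For $\F\neq\Q$ the varieties are compact, and we obtain a converse theorem for Bruinier's generalisation \cite{Bru12} of the Borcherds lift (Corollary~\ref{cor:real}). Li, Zhang and Zuffetti \cite{LZZ26} recently proved injectivity results over totally real fields by means of Fourier expansions. They work under splitting hypotheses and with signature $(n,2)$ at every real place, so the two settings meet only for $\F=\Q$.

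Our starting point is taken from \cite{Met25}: cycle integrals of $\Lambda(g)$ are values of symmetric square type series, and these series can be sieved. Three further steps are required. First, we prove the Siegel--Weil formula in the form needed on a single connected cycle, including curves. Second, for $n=2$ the relevant value lies on the boundary of absolute convergence, where the sieve cannot be completed. We sieve finitely many primes only and use the non-vanishing of adjoint $L$-functions at $1$. Third, no sieve is available at the primes where $L$ has no hyperbolic plane. There we use a positivity argument in weighted $\ell^2$-spaces. The idea of playing the relations defining $S^+_{L,k}$ against coefficient bounds appears for prime level in \cite{Bru14}.

\section{Vector-valued modular forms}

\subsection{The adelic setting}

We use the conventions of \cite[\S\S2--3]{Bru12}. Let $\F$ be totally real with ring of integers $\OO$, different $\fd$ and adeles $\A$. We write $\Nm$ for norms, and $\psi$ for the character of $\F\backslash\A$ with $\psi_\infty(b)=e(\tr b)$. Let $(V,q)$ be a quadratic space over $\F$ of signature $(n,2)$ at the first real place and positive definite at the others. We always assume $n\ge2$ and put $k=1+n/2$.

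Let $L\subset V$ be an $\OO$-lattice which is even, that is, $q(L)\subset\fd^{-1}$. Let $L'$ be its dual for the trace form, and put $\LL=L'/L$. We say that $L$ \emph{splits a hyperbolic plane at $\fp$} if $L_\fp$ has an orthogonal summand with an isotropic basis $e_1,e_2$ such that $(e_1,e_2)$ generates $\fd_\fp^{-1}$. Let $\Sigma$ be the finite set of primes where this fails, and let $\fB$ be the set of integral ideals supported on $\Sigma$.

The metaplectic cover $G$ of $\SL_2(\A)$ acts on Schwartz functions on $V(\A)$ by the Weil representation $\omega$. Write $u(b)$ for the upper unipotent elements and $d(t)$ for a lift of $\operatorname{diag}(t,t^{-1})$. Then
\[
\omega(u(b))\varphi(x)=\psi(bq(x))\varphi(x),\qquad \omega(d(t))\varphi(x)=\chi(d(t))|t|^k\varphi(tx)
\]
with a unitary character $\chi$. For $\tau\in\mathbb H^{[\F:\Q]}$ with imaginary part $v$, let $\gamma_\tau=u(\operatorname{Re}\tau)d(\sqrt v)$ be the standard archimedean element.

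For $\mu\in\LL$ let $\varphi_\mu$ be the characteristic function of $\mu+\hat L$. We view $g\in S_{L,k}$ as a family $(g_\mu)$ of holomorphic cusp forms of parallel weight $k$ on $\SL_2(\F)\backslash G$ such that $\varphi_\mu\mapsto g_\mu$ is equivariant for the preimage of $\SL_2(\hat\OO)$. For totally positive $m\in\F$ and $t\in\A_f^\times$ define $a(\mu,m,t)$ by
\begin{equation}\label{eq:whit}
\int_{\F\backslash\A}g_\mu(u(b)\gamma_\tau d(t))\psi(-mb)\,db=a(\mu,m,t)\,\chi(d(t))|t|^k\,\Nm(v)^{k/2}e(\tr m\tau).
\end{equation}
Thus $a(\mu,m,1)$ is the usual Fourier coefficient. Equivariance and left invariance give
\begin{equation}\label{eq:inv}
a(w\mu,m,wt)=a(\mu,m,t)\quad(w\in\hat\OO^\times),\qquad a(\mu,m,\alpha t)=a(\mu,\alpha^2m,t)\quad(\alpha\in\F^\times).
\end{equation}

\begin{de}
Fix a set $\mathcal M$ of representatives for the totally positive square classes of $\F$. An \emph{index} is a triple $i=(m,\fa,\lambda)$, where $m\in\mathcal M$, $\fa$ is a fractional ideal, and $\lambda\in\fa^{-1}L'/\fa^{-1}L$ satisfies $q(\lambda)\equiv m\bmod\fa^{-2}\fd^{-1}$. Let $I$ be the set of indices. Put $a_g(i)=a(t\lambda,m,t)$, where $t\in\A_f^\times$ generates $\fa$. Integral ideals act on $I$ by
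\[
\fb\cdot(m,\fa,\lambda)=(m,\fb\fa,\lambda+(\fb\fa)^{-1}L).
\]
\end{de}

By \eqref{eq:inv}, $a_g(i)$ is well defined and equals $a_g(-i)$, where $-i=(m,\fa,-\lambda)$. The classical index $(\mu,\alpha^2m)$ corresponds to $(m,\alpha\OO,\alpha^{-1}\mu)$. For $\F=\Q$ we take $\alpha>0$. This identifies $I$ with the set of classical indices, and the action becomes $b\cdot(\mu,m)=(b\mu,b^2m)$.

The congruence forces $m\fa^2$ into a fixed fractional ideal. Hence, for given $i$, the equation $\fb j=i$ has finitely many solutions $(\fb,j)$, and at most $|\LL|$ for each $\fb$. Write $[i]$ for the characteristic function of $i$, and $\mob$ for the M\"obius function on ideals. We have the mutually inverse relations
\begin{equation}\label{eq:mob}
[i]^*:=\sum_{\fb j=i}\mob(\fb)[j],\qquad [i]=\sum_{\fb j=i}[j]^*.
\end{equation}
So the $[i]^*$ form a $\Z$-basis of $\Z[I]$. Put $a_g^*(i)=[i]^*(g)$.

\subsection{Coefficients in a square class}

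Fix $g\in S_{L,k}$ and $m\in\mathcal M$.

\begin{lemma}\label{lem:bound}
For every $\varepsilon>0$ we have $a_g(m,\fa,\lambda)=O(\Nm\fa^{\,n/2+\varepsilon})$.
\end{lemma}

\begin{proof}
Write each $g_\mu$ as a finite sum of pure tensors in irreducible cuspidal representations. If $k$ is integral, we may take these to be representations of $\GL_2(\A)$ of parallel weight $k$ and restrict to $\SL_2(\A)$. They are tempered at all finite places, by Deligne for $\Q$ and by \cite{Bla06} in general. If $k$ is half-integral, then $k\ge5/2$ and no unary theta series occur. Waldspurger's correspondence \cite{Wal91} with $\mathrm{PGL}_2$ in parallel weight $2k-1$ then gives temperedness again.

For a pure tensor, the integral \eqref{eq:whit} is a product of local Whittaker functions $W_\fp$. Temperedness gives $W_\fp(d(t))=O(|t|_\fp^{1-\varepsilon})$. At almost all $\fp$, the formula for the normalised spherical Whittaker function gives $|W_\fp(d(t))|\le(2\operatorname{ord}_\fp t+1)|t|_\fp$ for $t\in\OO_\fp$. The product is therefore $O(|t|^{1-\varepsilon})$. Now divide by $|t|^k=\Nm\fa^{-k}$.
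\end{proof}

\begin{lemma}\label{lem:euler}
Let $n=2$, and let $T$ be a sufficiently large finite set of primes. There are linearly independent multiplicative functions $\alpha_1,\dots,\alpha_h$ on the integral ideals $\fc$ prime to $T$, and functions $\beta_\nu(i)=O(\Nm\fa^{1+\varepsilon})$ on the indices $i=(m,\fa,\lambda)$ with $\fa$ supported on $T$, such that
\[
a_g(\fc i)=\sum_\nu\alpha_\nu(\fc)\beta_\nu(i).
\]
For each finite $T'\supset T$, the series $\sum_{\fc\text{ prime to }T'}\alpha_\nu(\fc)\Nm\fc^{-s}$ is bounded away from $0$ as $s\downarrow2$.
\end{lemma}

\begin{proof}
Decompose the $g_\mu$ as in the last proof, with finitely many unitary cuspidal representations $\Pi$ of $\GL_2(\A)$. Here $\chi$ is a quadratic or trivial Hecke character. Let $T$ contain the primes occurring in $2$, $m$, $\fd$ or $|\LL|$, and those at which $\chi$ or one of the pure tensors is ramified. An idele which generates $\fc$ and is $1$ at $T$ acts trivially on $\LL$. The factorisation of Whittaker functions therefore gives the asserted formula and bound with the functions
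\[
\alpha_\Pi(\fc)=\chi(\fc)\,\omega_\Pi(\fc)^{-1}\lambda_\Pi(\fc^2)\,\Nm\fc .
\]
Here $\omega_\Pi$ is the central character, and $\lambda_\Pi$ denotes the unitarily normalised Hecke eigenvalues. Comparing Euler factors,
\[
\sum_{\fc\text{ prime to }T'}\alpha_\Pi(\fc)\Nm\fc^{-s}=\frac{L^{T'}(s-1,\operatorname{Ad}\Pi\otimes\chi)}{\zeta_\F^{T'}(2s-2)}.
\]
By \cite{GJ78}, the numerator is a product of partial $L$-functions of unitary cuspidal representations of general linear groups. By \cite{JS76}, it has a non-zero value or a pole at $s=2$. Finally, choose a maximal linearly independent subfamily of the $\alpha_\Pi$ and express the others through it.
\end{proof}

\section{Orthogonal setting}

Let $\D$ be one component of the Grassmannian of oriented negative planes in $V$ at the first real place. Fix a neat congruence subgroup $\Gamma\subset\Gamma(L)$ and put $Y=\Gamma\backslash\D$. This is a connected complete K\"ahler manifold of dimension $n$. It is compact unless $V$ is isotropic, which forces $\F=\Q$. Complex cohomology injects under finite coverings, so our results do not depend on $\Gamma$.

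\subsection{Special divisors}

For $x\in V$ with $q(x)\in\mathcal M$ put
\[
\fa_x=\{\alpha\in\F\mid\alpha x\in L'\},\qquad\iota(x)=(q(x),\fa_x,x+\fa_x^{-1}L)\in I.
\]
For $i=(m,\fa,\lambda)$ define the \emph{special divisor} and its \emph{primitive part} by
\[
Z(i)=\sum_{x\in\lambda,\ q(x)=m}\D_x,\qquad Z^*(i)=\sum_{\iota(x)=i}\D_x .
\]
For a classical index, $Z(i)$ is the divisor $Z(\mu,m)$ of the introduction. A vector $x$ occurs in $Z(i)$ exactly when $i=\fb\,\iota(x)$ for an integral ideal $\fb$. Hence $Z([i]^*)=Z^*(i)$ by \eqref{eq:mob}.

Let $I_1$ be the image of $\iota$, and let $I_0=I\setminus I_1$. We have $Z^*(i)=Z^*(-i)$, and $Z^*(i)=0$ for $i\in I_0$. The divisors $Z^*(i)$ with $i\in I_1/\pm$ are non-zero and have no common components, so there are no further relations. Consequently
\begin{equation}\label{eq:plus}
S^+_{L,k}=\{g\in S_{L,k}\mid a_g^*(i)=0\text{ for all }i\in I_0\}.
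\end{equation}

\begin{lemma}\label{lem:local}
If $\fc$ is prime to $\Sigma$, then $i\in I_1$ if and only if $\fc i\in I_1$. If $\Sigma$ is empty, then $I_1=I$.
\end{lemma}

\begin{proof}
The index $i=(m,\fa,\lambda)$ lies in $I_1$ if and only if $\lambda$ contains a vector of norm $m$ which is primitive in $\fa^{-1}L'_\fp$ for all $\fp$. Outside a finite set of primes, every vector of norm $m$ in $\fa^{-1}L_\fp$ satisfies the local requirement. At the remaining primes the requirement is open. Since $V$ is indefinite of dimension at least $4$, strong approximation for the quadric $q=m$ \cite[104:3]{OM63} shows that it suffices to satisfy the requirement at each $\fp$ separately.

This is always possible for $\fp\notin\Sigma$, as in \cite[Lemma 6.6]{Met25}. Indeed, after scaling by a generator of $\fa_\fp$, take a vector $y+\beta e_1+e_2$, where $y\perp e_1,e_2$ represents the given coset and $\beta\in\OO_\fp$ adjusts the norm. For $\fp\in\Sigma$, the requirements for $i$ and for $\fc i$ are identical.
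\end{proof}

\section{Siegel--Weil formula}

\subsection{Kudla--Millson Schwartz form}

Let $\varphi_\infty$ be the product of the Kudla--Millson form $\varphi_{\rm KM}$ at the first real place and the Gaussians at the others. Then $\Omega=\varphi_{\rm KM}(0)$ is the negative of the invariant K\"ahler form. For a Schwartz function $\varphi$ on $V(\A_f)$, the theta series
\[
\theta(\gamma,\varphi)=\sum_{x\in V}\omega(\gamma)(\varphi_\infty\otimes\varphi)(x)
\]
has parallel weight $k$ in $\gamma\in G$ and is a closed $(1,1)$-form on $\D$. The next lemma is known in substance, see \cite[Remark 4.15]{ES18} and \cite{BZ26}.

\begin{lemma}\label{lem:prim}
At each point of $\D$, the function $\theta(\cdot,\varphi)\wedge\Omega^{n-1}$ is orthogonal to all holomorphic cusp forms of weight $k$. This also holds for $n=1$.
\end{lemma}

\begin{proof}
We use the Fock model \cite[Appendix A]{BF04} and ignore non-zero constants. The Gaussian $\varphi_0$ of the majorant is the polynomial $1$, and
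\[
\varphi_{\rm KM}=\sum_{a,b\le n}z_az_b\,\omega_{a,n+1}\wedge\omega_{b,n+2},\qquad\Omega=\sum_{a\le n}\omega_{a,n+1}\wedge\omega_{a,n+2}.
\]
Hence $\varphi_{\rm KM}\wedge\Omega^{n-1}=(\sum_{a\le n} z_a^2)\,\Omega^n$. The polynomial $\sum z_a^2$ is the image of $\varphi_0$ under the raising operator. The adjoint lowering operator annihilates holomorphic forms.
\end{proof}

\subsection{A geometric integral}

Let $q(x)$ be totally positive. The space $U=x^\perp$ has signature $(n-1,2)$, and its theta series $\theta_U$ have weight $\kappa=k-1/2>1$. Call $x$ \emph{exceptional} if $n=3$ and $U$ has Witt rank $2$. This forces $\F=\Q$ and, by comparing determinants, determines the square class of $q(x)$.

Let $\varphi$ be a Schwartz function on $U(\A_f)$. Let $Y_U$ be the quotient of $\D_x$ by a neat congruence subgroup fixing $\varphi$. Define $\Phi$ by $\Phi(\gamma)\Omega=\omega(\gamma)(\varphi_\infty\otimes\varphi)(0)$, with all objects taken for $U$. Let $P\subset\SL_2$ be the upper Borel subgroup, and put $H(\gamma)=|t|$ if $d(t)$ is the torus part of the Iwasawa decomposition of $\gamma$. Set
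\[
J(\gamma)=\frac{\int_{Y_U}\theta_U(\gamma,\varphi)\wedge\Omega^{n-2}}{\int_{Y_U}\Omega^{n-1}},\qquad E(\gamma,s)=\sum_{\delta\in P(\F)\backslash\SL_2(\F)}\Phi(\delta\gamma)H(\delta\gamma)^s .
\]
In Weil's range of convergence, the following is a form of Kudla's geometric Siegel--Weil formula \cite[\S4]{Kud03}. We give a proof because we need a single connected component, and we need modular curves.

\begin{prop}\label{prop:SW}
If $x$ is not exceptional, then $E(\gamma,s)$ is holomorphic at $s=0$ and $E(\gamma,0)=J(\gamma)$.
\end{prop}

\begin{proof}
We regard a form $A$ of weight $\kappa$ as the family of functions $\tau\mapsto\Nm(v)^{-\kappa/2}A(\gamma_\tau\gamma_f)$, where $\gamma_f$ runs through the finite part of $G$. We first check two facts. The integral defining $J$ converges absolutely, with a bound of moderate growth in $\gamma$. Moreover, $J$ is annihilated by the weight $\kappa$ Laplacians and has constant terms of the shape $\Phi(\gamma_f)+c(\gamma_f)\Nm(v)^{1-\kappa}$.

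If $U$ is anisotropic or $n\ge3$, Weil's criterion \cite{Wei65} gives the convergence and growth for the theta series of every Schwartz function. The lowering operator maps $\varphi_{\rm KM}$ to $-dd^c\varphi_0$ \cite[Theorem 4.4]{BF04}. By Stokes' theorem for integrable forms on the complete manifold $Y_U$, the function $J$ is thus holomorphic. Its constant term is $\Phi(\gamma_f)$, because the contribution of the non-zero isotropic vectors tends to $0$ as $v\to\infty$ by dominated convergence.

In the remaining case $Y_U$ is a modular curve. Partial Poisson summation at its cusps bounds $\theta_U/\Omega$ uniformly on $Y_U$ by a function of moderate growth in $\gamma$. Funke's Fourier expansion shows that $J$ is harmonic of weight $3/2$ with constant term $\Phi(\gamma_f)+c(\gamma_f)v^{-1/2}$. See \cite{Fun02} and \cite[\S4]{BF06}.

The series $E$ continues meromorphically in $s$. Its Laplace eigenvalues vanish at $s=0$, and its constant terms have the shape
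\[
\Phi(\gamma_f)\Nm(v)^{s/2}+c(\gamma_f,s)\Nm(v)^{1-\kappa-s/2}.
\]
If $E$ has a pole at $s=0$, let $A$ be its leading Laurent coefficient. Otherwise let $A=J-E(\cdot,0)$. In both cases $A$ is an automorphic form which is annihilated by the Laplacians and whose constant terms are multiples of $\Nm(v)^{1-\kappa}$. As $\kappa>1$, it is square integrable. It is therefore annihilated by the lowering operators, that is, holomorphic. Its constant terms must then vanish, so $A$ is a holomorphic cusp form. But $E$ is orthogonal to these, and so is $J$ by Lemma~\ref{lem:prim} applied to $U$. Hence $A=0$, which proves both assertions.
\end{proof}

\section{Theta lifts}

\subsection{The Borcherds lift}\label{ssec:Bor}

For $\F=\Q$ we need two facts besides the properties of $\Psi(f)$ recalled in the introduction. The spaces $S_{L,k}$ and $M^!_{L^-,2-k}$ have bases with integral Fourier coefficients \cite{McG03}. Further, a finitely supported $c$ on $I$ with $c(i)=c(-i)$ is the principal part of a form in $M^!_{L^-,2-k}$ if and only if it annihilates $S_{L,k}$ \cite[Theorem 3.1]{Bor99}. If $c$ is rational, we choose this form with rational coefficients.

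For $\F\ne\Q$, Bruinier \cite{Bru12} attaches a Whittaker form $f$ to each $c$ supported on finitely many classical indices. It is weakly holomorphic in his sense precisely when $c$ annihilates $S_{L,k}$. If in addition $c$ is integral, there is a meromorphic modular form $\Psi(f)$ with divisor $Z(c)$ such that $-\log\|\Psi(f)\|^2$ is the regularised theta lift of $f$ \cite[Theorem 1.3]{Bru12}.

\subsection{The Kudla--Millson lift}

For $g\in S_{L,k}$ define a closed $(1,1)$-form on $Y$ by
\[
\Lambda(g)=\sum_{\mu\in\LL}\int_{\SL_2(\F)\backslash\SL_2(\A)}g_\mu(\gamma)\,\overline{\theta(\gamma,\varphi_\mu)}\,d\gamma .
\]
Conversely, let $\eta$ be a closed compactly supported $(2n-2)$-form on $Y$ with $\int_Y\Omega\wedge\eta=0$. Apply the theorem of Kudla and Millson \cite[Theorem 2]{KM90} to all translates $\omega(\gamma_f)\varphi_\mu$. It shows that the functions $\int_Y\theta(\cdot,\varphi_\mu)\wedge\eta$ are the components of a cusp form $g_\eta\in S_{L,k}$, with
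\begin{equation}\label{eq:KM}
a_{g_\eta}(i)=\int_{Z(i)}\eta .
\end{equation}
In particular $g_\eta\in S^+_{L,k}$. By definition, $\langle g,g_\eta\rangle=\int_Y\Lambda(g)\wedge\bar\eta$.

\begin{lemma}\label{lem:hodge}
If $\Lambda(g)$ is cohomologous on $Y$ to a multiple $\rho\,\Omega$, then $\Lambda(g)=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:prim}, $\Lambda(g)\wedge\Omega^{n-1}=0$. So $\Lambda(g)$ is closed and primitive, hence harmonic. If $Y$ is compact, the square of its $L^2$-norm is a multiple of
\[
\int_Y\Lambda(g)\wedge\overline{\Lambda(g)}\wedge\Omega^{n-2}=\rho\int_Y\overline{\Lambda(g)}\wedge\Omega^{n-1}=0 .
\]

Let $Y$ be non-compact and $n=2$. By the tower property \cite{Ral84}, the constant terms of $\Lambda(g)$ are theta lifts of the $g_\mu$ to spaces of signature $(1,1)$ or $(0,0)$. These lifts vanish. Indeed, the theta series of such spaces decompose into constants, incomplete Eisenstein series, and forms with the Casimir eigenvalue of a unitary principal series, and all of these are orthogonal to holomorphic cusp forms of weight $2$. Thus $\Lambda(g)$ is cuspidal and rapidly decreasing. By \cite[\S5]{Borel} it differs from a compactly supported closed form by the differential of a rapidly decreasing form. The computation above therefore remains valid.

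Let $Y$ be non-compact and $n\ge3$. Then $\Lambda(g)$ is square integrable \cite[\S4]{Bru14}, \cite[\S6]{BF04}. Square integrable harmonic forms compute the intersection cohomology of the Baily--Borel compactification \cite{Loo88,SS90}. In degree $2$ this injects into $H^2(Y,\C)$, since the boundary has codimension at least $2$. Hence $\Lambda(g)=\rho\,\Omega$, and primitivity gives $\rho=0$.
\end{proof}

\section{Results on theta lifts}

\subsection{Cycle integrals}

For $g\in S_{L,k}$ and $i\in I$ put
\[
L_i(g,s)=\sum_{\fb\subset\OO}a_g(\fb i)\,\Nm\fb^{-s}.
\]
By Lemma~\ref{lem:bound}, this converges absolutely for $\operatorname{Re}s>1+n/2$. The point $s=n$ lies in that half-plane if $n\ge3$, and on its boundary if $n=2$. The following extends \cite[Theorem 6.3]{Met25}. The Rankin--Selberg integral in the proof goes back to Shimura \cite{Shi75}.

\begin{prop}\label{prop:cycle}
Let $x\in V$ with $q(x)=m\in\mathcal M$ be non-exceptional. There is a constant $C_x\ne0$ such that
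\[
\int_{\Gamma_x\backslash\D_x}\Lambda(g)\wedge\Omega^{n-2}=C_x\lim_{s\downarrow n}L_{\iota(x)}(g,s).
\]
\end{prop}

\begin{proof}
On $\D_x$, the form $\varphi_\infty$ is the product of the Gaussian of $\F x$ and the corresponding form for $U=x^\perp$. Each $\varphi_\mu$ is a finite sum of tensor products for the decomposition $V=\F x\oplus U$. After shrinking $\Gamma_x$, Proposition~\ref{prop:SW} applies to the factors on $U$.

For $y\in\F x$ define $\xi_\mu$ by $\xi_\mu(\gamma,y)\Omega=\omega(\gamma)(\varphi_\infty\otimes\varphi_\mu)(y)|_{\D_x}$. The unary theta series of $\F x$ is automorphic, so it may be moved inside the sum defining $E$. The growth bound in the proof of Proposition~\ref{prop:SW} allows us to interchange the two integrations. Up to a non-zero factor, the cycle integral is therefore the value at $s=0$ of
\[
\mathcal R(s)=\sum_\mu\int_{\SL_2(\F)\backslash\SL_2(\A)}g_\mu(\gamma)\sum_{\delta\in P(\F)\backslash\SL_2(\F)}H(\delta\gamma)^s\sum_{\alpha\in\F}\overline{\xi_\mu(\delta\gamma,\alpha x)}\,d\gamma .
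\]
This function is meromorphic, and holomorphic at $s=0$.

For large $s$ we unfold the sum over $\delta$. The term $\alpha=0$ drops out since $g$ is cuspidal. The remaining terms are permuted simply transitively by the diagonal torus of $P(\F)$, so they unfold as well. We obtain the integral of $\sum_\mu g_\mu(\gamma)\overline{\xi_\mu(\gamma,x)}H(\gamma)^s$ over $u(\F)\backslash\SL_2(\A)$. This integrand is right invariant under the maximal compact subgroup, and
\[
\xi_\mu(u(b)\gamma_\tau d(t),x)=\psi(mb)\,\Nm(v)^{k/2}e(\tr m\tau)\,\chi(d(t))|t|^k\varphi_\mu(tx).
\]
We now use the Iwasawa decomposition, \eqref{eq:whit}, and $2k-2=n$. Up to a positive constant,
\[
\mathcal R(s)=\int\Nm(v)^{(n+s)/2}e^{-4\pi\tr(mv)}\,d^\times v\;\cdot\sum_{\fa\subset\fa_x}a_g(m,\fa,x+\fa^{-1}L)\,\Nm\fa^{-n-s}.
\]
The integral is holomorphic and non-zero at $s=0$. The sum equals $\Nm\fa_x^{-n-s}L_{\iota(x)}(g,n+s)$.
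\end{proof}

\subsection{The primes with a hyperbolic split}

Call $m\in\mathcal M$ exceptional if it is the norm of an exceptional vector. There is at most one such $m$.

\begin{lemma}\label{lem:sieve}
Let $\Lambda(g)=0$, and let $i=(m,\fa,\lambda)\in I_1$ with $m$ non-exceptional. Then
\[
A(i):=\sum_{\fb\in\fB}a_g(\fb i)\,\Nm\fb^{-n}=0 .
\]
\end{lemma}

\begin{proof}
Let $R$ be a finite set of primes disjoint from $\Sigma$, and let $j\in I_1$ have first entry $m$. Write $L_j^R$ for the subseries of $L_j$ over the ideals prime to $R$. As in \cite[Lemma 6.8]{Met25}, inclusion--exclusion gives
\begin{equation}\label{eq:sieve}
L^R_j(g,s)=\sum_{\fr\text{ supported on }R}\mob(\fr)\,\Nm\fr^{-s}L_{\fr j}(g,s)\longrightarrow0\qquad(s\downarrow n).
\end{equation}
Here we used $\fr j\in I_1$ (Lemma~\ref{lem:local}) and Proposition~\ref{prop:cycle}. If $n\ge3$, the series $L_i(g,n)$ converges absolutely. The lemma then follows by letting $R$ exhaust the primes outside $\Sigma$.

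Let $n=2$. Apply Lemma~\ref{lem:euler} with a set $T$ containing $\Sigma$ and the support of $\fa$. The linear independence of the $\alpha_\nu$ is witnessed by $h$ ideals: there are $\fc_1,\dots,\fc_h$ prime to $T$ such that the matrix $(\alpha_\nu(\fc_l))$ is invertible. Let $T'$ consist of $T$ and the prime divisors of the $\fc_l$, and take $R=T'\setminus\Sigma$. An ideal prime to $R$ is uniquely a product $\fb\fc$ with $\fb\in\fB$ and $\fc$ prime to $T'$. For $s>2$ we find
\[
L^R_{\fc_li}(g,s)=\sum_\nu\alpha_\nu(\fc_l)A_\nu(s)D_\nu(s),
\]
where
\[
A_\nu(s)=\sum_{\fb\in\fB}\beta_\nu(\fb i)\,\Nm\fb^{-s},\qquad D_\nu(s)=\sum_{\fc\text{ prime to }T'}\alpha_\nu(\fc)\,\Nm\fc^{-s}.
\]
We have $\fc_li\in I_1$, so \eqref{eq:sieve} applies for every $l$. Inverting the matrix shows that $A_\nu(s)D_\nu(s)\to0$ as $s\downarrow2$ for every $\nu$. By Lemma~\ref{lem:euler}, $D_\nu(s)$ stays away from $0$. Since $\Sigma$ is finite, $A_\nu$ converges absolutely for $s>1$. Thus $A_\nu(2)=0$, and $A(i)=\sum_\nu A_\nu(2)=0$.
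\end{proof}

\subsection{The primes without a hyperbolic split}

\begin{prop}\label{prop:inj}
The lift $\Lambda$ is injective on $S^+_{L,k}$.
\end{prop}

\begin{proof}
Let $g\in S^+_{L,k}$ with $\Lambda(g)=0$, and write $a=a_g$. Define
\[
B(i)=\sum_{\fb\in\fB,\ \fb j=i}\mob(\fb)\,a(j)=\sum_{\fc\text{ prime to }\Sigma,\ \fc j=i}a_g^*(j).
\]
By \eqref{eq:plus} and Lemma~\ref{lem:local}, $B$ vanishes on $I_0$. M\"obius inversion gives
\begin{equation}\label{eq:aB}
a(i)=\sum_{\fb\in\fB,\ \fb j=i}B(j).
\end{equation}

Fix a non-exceptional $m$. Let $I'$ be the set of indices $(m,\fa,\lambda)$ for which the part of $\fa$ prime to $\Sigma$ is a given ideal. For $0<\delta\le1$ consider the scalar product
\[
\langle a_1,a_2\rangle_\delta=\sum_{i=(m,\fa,\lambda)\in I'}a_1(i)\overline{a_2(i)}\,\Nm\fa^{-n-\delta}.
\]
Since $\Sigma$ is finite, Lemma~\ref{lem:bound} shows that $\|a\|_\delta<\infty$. For $\fb\in\fB$ put $U_\fb a(j)=a(\fb j)$. The fibres of $j\mapsto\fb j$ have at most $|\LL|$ elements. Hence
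\begin{equation}\label{eq:norms}
\|U_\fb a\|_\delta\le|\LL|^{1/2}\,\Nm\fb^{(n+\delta)/2}\|a\|_\delta,\qquad\|B\|_\delta\le2^{|\Sigma|}|\LL|^{1/2}\|a\|_\delta,
\end{equation}
the second by Cauchy--Schwarz for each of the $2^{|\Sigma|}$ squarefree $\fb$. These bounds justify the rearrangements which follow.

By Lemma~\ref{lem:sieve}, $A$ vanishes on $I'\cap I_1$, while $B$ vanishes on $I_0$. Therefore
\[
0=\langle A,B\rangle_\delta=\sum_{\fb\in\fB}\Nm\fb^{-n}\langle U_\fb a,B\rangle_\delta .
\]
On the other hand, inserting \eqref{eq:aB} into the second argument of $\langle a,a\rangle_\delta$ gives
\[
\|a\|_\delta^2=\sum_{\fb\in\fB}\Nm\fb^{-n-\delta}\langle U_\fb a,B\rangle_\delta .
\]
Subtracting and using \eqref{eq:norms}, we obtain
\[
\|a\|_\delta^2\le\|a\|_\delta^2\cdot2^{|\Sigma|}|\LL|\sum_{\fb\in\fB}(1-\Nm\fb^{-\delta})\,\Nm\fb^{(\delta-n)/2}.
\]
The last sum is dominated by $\sum_{\fb\in\fB}\Nm\fb^{-1/2}<\infty$, so it tends to $0$ with $\delta$. For small $\delta$ this forces $\|a\|_\delta=0$. Thus $a(i)=0$ whenever the first entry of $i$ is non-exceptional.

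It remains to treat the case in which $\F=\Q$, $k=5/2$, and all exponents in the Fourier expansion of $g$ lie in one square class. Lemma~\ref{lem:bound} then gives, for some $C>0$,
\[
v^{5/2}\int_0^1\|g(b+\sqrt{-1}\,v)\|^2\,db\ll v^{5/2}\sum_{j\ge1}j^{3+2\varepsilon}e^{-Cj^2v}\ll v^{1/2-\varepsilon}\qquad(v\to0).
\]
By the equidistribution of closed horocycles, the left hand side tends to a positive multiple of $\langle g,g\rangle$. Hence $g=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:KM}]
Let $\mathcal G\subset S^+_{L,k}$ be the space of all forms $g_\eta$. By Poincar\'e duality, $g$ is orthogonal to $\mathcal G$ if and only if $\Lambda(g)$ is cohomologous to a multiple of $\Omega$. By Lemma~\ref{lem:hodge}, this means that $\mathcal G^\perp=\ker\Lambda$. Proposition~\ref{prop:inj} now gives $S^+_{L,k}\cap\mathcal G^\perp=0$, that is, $\mathcal G=S^+_{L,k}$. If $\Sigma$ is empty, then $S^+_{L,k}=S_{L,k}$ by \eqref{eq:plus} and Lemma~\ref{lem:local}. This proves a).

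By Poincar\'e duality and \eqref{eq:KM}, the equality $\mathcal G=S^+_{L,k}$ also shows that
\begin{equation}\label{eq:crit}
[Z(c)]\in\C[\Omega]\quad\Longleftrightarrow\quad c\text{ annihilates }S^+_{L,k}.
\end{equation}
By \eqref{eq:plus}, the right hand side holds if and only if $c$ agrees on $S_{L,k}$ with a finite linear combination $c_0$ of the $[i]^*$ with $i\in I_0$. In that case $Z(c_0)=0$, and $c'=c-c_0$ has the properties required in b). The opposite implication follows from \eqref{eq:crit} applied to $c'$.
\end{proof}

\subsection{Converse theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The order of $F$ along $\D_x$ depends only on $\iota(x)$. Call it $o(\iota(x))$, and put $c=\sum_{i\in I_1}o(i)[i]^*$. Then $c$ is integral and symmetric, and $\dv F=\frac12Z(c)$. By the Poincar\'e--Lelong formula for $\log\|F\|$, the divisor $Z(c)$ is cohomologous to a multiple of $\Omega$. Only these properties of $c$ will be used for a) and c).

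By \S\ref{ssec:Bor}, the image of $\Z[I]$ in the dual of $S_{L,k}$ is a lattice in a rational structure. Let $M$ be its quotient by the images of the $[i]^*$ with $i\in I_0$. Let $N_0$ be the exponent of the finite torsion subgroup of $M$. By \eqref{eq:crit} and \eqref{eq:plus}, the class of $c$ in $M$ is torsion. Thus $N_0c-c_0$ annihilates $S_{L,k}$ for an integral $c_0$ with $Z(c_0)=0$. Adding its image under $i\mapsto-i$, we get the integral principal part of a form $f$ with $\dv\Psi(f)=2N_0\dv F$. This proves a) with $N=2N_0$. If $\Sigma$ is empty, then $c$ itself annihilates $S_{L,k}$, which proves c).

For b), put $h=F^N/\Psi(f)$, a modular form without zeros and poles. If $Y$ is compact, the weight of $h$ is $0$ because $\Omega$ is not exact, and $h$ is constant by the maximum principle. Otherwise the group is an irreducible lattice in a Lie group of real rank $2$, so its abelianisation is finite by Margulis' normal subgroup theorem. Some power of $h$ thus has integral weight and trivial character. By the Koecher principle, this power and its inverse are both holomorphic modular forms. Hence $h$ is constant.
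\end{proof}

If the lattice may be shrunk, no symmetry between the components of the divisor is needed. For $n=2$ the next statement covers arbitrary combinations of irreducible components of Hirzebruch--Zagier divisors, such as the divisors of the twisted products in \cite{BY07}.

\begin{cor}\label{cor:cong}
Let $\F=\Q$, and let $n\ge2$ exceed the Witt rank of $V$. Let $F$ be a meromorphic modular form for any congruence subgroup, and assume that each irreducible component of $\dv F$ is of the form $\D_x$. Then a power of $F$ is a constant multiple of a Borcherds product for some even lattice in $V$.
\end{cor}

\begin{proof}
Write $\mathsf H=\Spin(V)$. We may assume that the group is the image of $\Gamma'=\mathsf H(\Q)\cap K$, with $K\subset\mathsf H(\A_f)$ compact open. The divisor of $F$ is algebraic, so it consists of finitely many $\Gamma'$-orbits.

We claim that $\Gamma'x=V\cap Kx$ if $q(x)>0$. Let $y=\sigma x\in V$ with $\sigma\in K$. By Witt's theorem, $y=hx$ for some $h\in\SO(V)(\Q)$. The spinor norm of $\SO(x^\perp)(\Q)$ is surjective \cite[101:8]{OM63}, so we may take $h\in\mathsf H(\Q)$. By strong approximation for the stabiliser $\mathsf H_x=\Spin(x^\perp)$, we have $h^{-1}\sigma\in h'K$ for some $h'\in\mathsf H_x(\Q)$. Then $hh'\in\Gamma'$ maps $x$ to $y$, as claimed.

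The orbit $Kx$ is compact and open in the adelic quadric $q=q(x)$. Hence, for every sufficiently small even lattice $L_1$, the set $\Gamma'x$ consists of all vectors of norm $q(x)$ in a union of classes of $L_1'/L_1$. Choose one $L_1$ for all the orbits and apply Theorem~\ref{thm:main}.
\end{proof}

\begin{cor}\label{cor:real}
Let $\F\ne\Q$ and $n\ge2$, and assume that $L$ splits a hyperbolic plane at every finite place. Let $F$ be a meromorphic modular form for $\Gamma$ whose divisor is an integral linear combination of the $Z(\mu,m)$. Then $F$ is a constant multiple of Bruinier's lift $\Psi(f)$, restricted to $\D$, of a weakly holomorphic Whittaker form $f$.
\end{cor}

\begin{proof}
Write $\dv F=Z(c)$ with $c$ integral and supported on classical indices. By \eqref{eq:crit}, $c$ annihilates $S^+_{L,k}=S_{L,k}$, so the associated Whittaker form $f$ is weakly holomorphic. The quotient $F/\Psi(f)$ has no zeros or poles. It is constant because $Y$ is compact.
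\end{proof}

\subsection{The exponent}

We return to $\F=\Q$ and classical indices.

\begin{proof}[Proof of Theorem~\ref{thm:sharp} a)]
Let $L_0=II_{26,2}$ and $L=L_0(2)$, so that $\LL\cong L_0/2L_0$ has order $2^{28}$. Let $F$ be the Borcherds lift of $1/\Delta$ for $L_0$. It is a modular form of weight $12$ for $\Gamma(L)$, and in terms of $L$ its divisor is $\frac12Z(0,2)$.

Primitive vectors of $L'$ have non-zero class in $\LL$. Conversely, by Hensel's lemma every index $(\nu,m)$ with $\nu\ne0$ is primitively represented at $2$. The proof of Lemma~\ref{lem:local} shows that $I_0=\{(0,m)\mid m\ge1\}$. Suppose that $\dv\Psi(f)=N\dv F$, where $f$ has integral principal part $c$. Since $i=-i$ for all indices, $c-N[0,2]$ is an integral combination of the $[i]^*$ with $i\in I_0$. By \eqref{eq:mob}, it is thus an integral combination of the elements
\[
r_m=[0,m]-\sum_{\nu\in\LL,\ q(\nu)\equiv m/4}[\nu,m/4].
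\]
Note that $r_m(g)$ is the $m$-th Fourier coefficient of $g_0(\tau)-\sum_\nu g_\nu(4\tau)$.

Put $\mathcal E(\tau)=2E_2(2\tau)-E_2(\tau)\in M_2(\Gamma_0(2))$. Its Fourier expansion is congruent to $1$ modulo $24$. The basis vector $\fe_0\in\C[\LL]$ is fixed by $\Gamma_0(2)$, and its three translates under $\SL_2(\Z)$ are linearly independent. Hence every cusp form of weight $14$ for $\Gamma_0(2)$ is the zero component of an element of $S_{L,14}$. Choose $g$ with $g_0(\tau)=\Delta(2\tau)\mathcal E(\tau)$. The transformation under $\tau\mapsto-1/\tau$ gives
\[
\sum_\nu g_\nu(\tau)=2^{14}\tau^{-14}g_0(-1/\tau)=-2\Delta(\tau/2)\,\mathcal E(\tau/2).
\]
Therefore
\[
g_0(\tau)-\sum_\nu g_\nu(4\tau)=\Delta(2\tau)\bigl(\mathcal E(\tau)+2\mathcal E(2\tau)\bigr)\equiv0\pmod3 .
\]
So all $r_m(g)$ are divisible by $3$, while $a_g(0,2)=1$. We conclude that $0=c(g)\equiv N\pmod 3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp} b)]
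Choose primes $p\equiv1$ and $p'\not\equiv0,\pm1\pmod\ell$ such that $p'$ is not an $\ell$-th power modulo $p$. By a theorem of Ribet \cite[Theorems 1.2 and 2.3]{Yoo19}, no newform of weight $2$ for $\Gamma_0(pp')$ has eigenvalues $a_r\equiv1+r$ for almost all primes $r$, modulo a prime above $\ell$. Consider the Hecke ring spanned by the $T_m$ with $(m,\ell pp')=1$, with its degree homomorphism $T_m\mapsto\sum_{b\mid m}b$. By Ribet's theorem, the annihilator of the newforms is not contained in the kernel of the degree modulo $\ell$. So there is an integral combination $\mathcal T=\sum b_mT_m$ which annihilates all newforms and has degree prime to $\ell$.

Let $L$ be a maximal order in the indefinite quaternion algebra of discriminant $pp'$, equipped with the reduced norm. Let $X$ be the associated Shimura curve. The modular variety of $L$ is commensurable with $X\times X$, and $\frac12Z(0,m)$ is the Hecke correspondence $T_m$. By the Jacquet--Langlands correspondence, $\mathcal T$ annihilates $H^1(X,\C)$. Its degrees over the two factors agree. By the K\"unneth formula, $Z=\frac12\sum b_mZ(0,m)$ is therefore cohomologous to a multiple of $\Omega$.

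The proof of Theorem~\ref{thm:main} a) shows that a positive multiple of $Z$ is the divisor of a Borcherds product. Extracting a root on $\D$ gives a modular form $F$ for $\Gamma(L)$ with divisor $Z$. Let $w$ be its weight. Counting zeros on a general fibre of $X\times X\to X$ yields
\[
w\,\frac{(p-1)(p'-1)}{12}=\deg\mathcal T .
\]
So $w$ is not $\ell$-integral. If $F^N$ is a multiple of $\Psi(f)$, then $Nw=c(0,0)/2$. It thus suffices to show that every $f\in M^!_{L^-,0}$ with integral principal part has $\ell$-integral coefficients.

The discriminant form $\LL$ is non-trivial and anisotropic of level $pp'$. Its Weil representation has no non-zero invariants, either in characteristic $0$ or modulo $\ell$. Indeed, a vector fixed by $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ is a multiple of $\fe_0$, which is not fixed by $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. In particular, $f$ is determined by its principal part, and it has rational coefficients with bounded denominators.

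Suppose that $f$ is not $\ell$-integral. Then for some $j\ge1$ the form $\ell^jf$ is $\ell$-integral, with non-zero reduction and with principal part divisible by $\ell$. The Weil representation is integral at $\ell$, so the expansions of the components at all cusps are integral at $\ell$ and have no poles after reduction. By the $q$-expansion principle, the components reduce to regular functions on the connected projective curve $X(pp')$ in characteristic $\ell$. These functions are constant and form a non-zero invariant vector modulo $\ell$, a contradiction.
\end{proof}

\end{document}
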